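# Holomorphic isometries of the disk into polydisks: Mok's problem, classification, and solvability by radicals

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mok asked whether every holomorphic isometry $(\Delta,k\,ds^2)\to(\Delta^p,ds^2)$ is built from root embeddings, diagonal maps and automorphisms. We show that this holds if and only if $p-k\le 2$. We classify the isometries for every $p$ and all positive weights: they correspond to exact covers of the orientation-reversing elements of a reflection group, together with freely chosen points on the circle. Finally, we prove that every such isometry is expressible by radicals.

## 1. Introduction

Identify the unit disk $\Delta$ with the upper half-plane $\mathbb H$, and put $\omega=|dz|^2/(\operatorname{Im}z)^2$ on $\mathbb C\setminus\mathbb R$. An *isometry with weights* $\lambda_1,\dots,\lambda_p>0$ is a tuple $F=(f_1,\dots,f_p)$ of nonconstant holomorphic maps $\mathbb H\to\mathbb H$ such that
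$$\sum_j\lambda_j\,f_j^*\omega=\omega. \tag{1}$$
When all weights equal $1/k$, these are the Bergman isometries $(\Delta,k\,ds^2)\to(\Delta^p,ds^2)$ without constant components. We denote this set by $HI_k(p)$.

Clozel and Ullmo [CU] conjectured that such maps are totally geodesic. Mok [M2] disproved this with the *root embeddings*
$$z\mapsto \big(e^{\pi i a/q}z^{1/q}\big)_{0\le a<q}\ \in HI_1(q).$$
Isometries can be combined by *substitution*: if $(g_i)$ is an isometry with weights $\mu_i$, replace a component $f$ of weight $\lambda$ by the components $g_i\circ f$ with weights $\lambda\mu_i$. We say that $F$ is *of Mok type* if, up to order, it arises from the identity by substituting automorphisms, root embeddings and diagonal maps $z\mapsto(z,\dots,z)$.

**Mok's problem** ([M1, pp. 262–263]; see also [CXY, §1.1]). Is every element of $HI_k(p)$ of Mok type?

### Previous results

- Ng [Ng] showed that $k$ is an integer with $1\le k\le p$, and that each $f_j$ is inverse to a rational function of degree at most $2^{p-1}$. He answered the problem affirmatively for $p\le3$. He also reduced isometries between polydisks to isometries of the disk.
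- Chan proved the global rigidity of the root embeddings [C1]. He gave affirmative answers for $p=4$ [C2], and for $p-k\le2$ and certain prescribed degrees (see [CXY, §1.2]). The problem was left open for $p\ge5$.
- For unequal weights, the case $p=2$ was settled in [CXY], and $p=3$ was studied in [JV].
- Jain [J] recently solved the analogous classification problem for the symmetrized bidisk.

### New results

**Theorem A.**

1. Let $1\le k\le p$. Every element of $HI_k(p)$ is of Mok type if and only if $p-k\le2$.
2. There is no $p_0$ such that the root embeddings, together with all isometries having at most $p_0$ components, generate all isometries by substitution.
3. Some element of $HI_2(8)$ has a component that occurs in no isometry of Mok type.

In particular, the list for $HI_1(4)$ in [C2] is incomplete. Section 2 verifies a counterexample by direct computation.

To state the classification, let
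$$W_m=\langle r_1,\dots,r_m\mid r_i^2=1\rangle,\qquad m\ge2,$$
with indices modulo $m$. Words of odd length are called *reversing*, and conjugates of the $r_i$ are called *reflections*. A subgroup $H$ of finite index $s$ is a *disk subgroup* if it contains a reflection and
$$\sum_{i=1}^m(s-c_i)=2s-2, \tag{2}$$
where $c_i$ is the number of cycles of $r_ir_{i+1}$ on $H\backslash W_m$.

Let $b=(b_1,\dots,b_m)$ be distinct points of $\mathbb{RP}^1$ in cyclic order. In §3.1 we attach to $(H,b)$ a map $f_{H,b}:\mathbb H\to\mathbb H$, defined up to postcomposition with an automorphism. It is an inverse branch of a real rational function of degree $s$ whose critical values lie in $b$.

**Theorem B.** A tuple $(f_1,\dots,f_p)$ is an isometry with weights $\lambda_j>0$ if and only if $f_j=f_{H_j,b}$ for some $b$ and some disk subgroups $H_j\le W_m$ satisfying
$$\sum_{j:\ g\in H_j}\lambda_j=1\qquad\text{for every reversing } g. \tag{3}$$
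Given $b$, the subgroup $H_j$ is determined by $f_j$. Its index is at most $2^{p-1}$, and one can take $m\le p2^p$.

Thus for each $p$ there is a finite, computable list of types $(m;H_1,\dots,H_p)$. For each type, the weights are the positive solutions of a finite linear system, and the points $b_i$ are arbitrary.

The last theorem shows that roots nevertheless suffice to write down every isometry.

**Theorem C.** Let $f$ be a component of an isometry with arbitrary positive weights, and let $R$ be the real rational function with $R\circ f=\mathrm{id}$. Then $R$ is a composition of real Möbius maps and real rational maps of the following kinds:

- $z^\ell$, with $\ell$ an odd prime;
- maps of degree $2$;
- maps of degree $4$ with monodromy group $\mathrm{Alt}_4$.

Hence every holomorphic isometry of the disk into a polydisk is expressible by radicals. If $\deg R$ is odd, then $f$ is a component of an isometry of Mok type.

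Theorem C uses the classification of finite simple groups; Theorems A and B do not. By Theorem A(3), oddness cannot be dropped from the last assertion. We do not decide whether the quartic factors are ever needed.

## 2. A new isometry into the 4-disk

On $\Delta$, put $u_j=\sqrt{1-i^jz}$ with $u_j(0)=1$. Let $\zeta=e^{\pi i/4}$, and define
$$\alpha=u_0+\sqrt2u_1-u_2,\qquad \beta=-\zeta u_0+\sqrt2u_1-\bar\zeta u_2,$$
$$\gamma=(1-\zeta)u_0+\sqrt2u_1-(1+\bar\zeta)u_2,\qquad \phi=\frac{\gamma}{\sqrt2\,\alpha}.$$

**Proposition 1.** The map $z\mapsto\big(\phi(z),\phi(iz),\phi(-z),\phi(-iz)\big)$ belongs to $HI_1(4)$. The function $\phi$ extends meromorphically across $i$, but not across $1$, $-i$ or $-1$.

*Proof.* Put $d_j=|1-i^jz|$ and $L_j=d_j+\sqrt2d_{j+1}-d_{j+2}$. Expanding gives
$$\gamma^2-2\alpha\beta=(1+i)u_0^2-2u_1^2+(1-i)u_2^2=0,$$
$$|\alpha|^2+|\beta|^2-|\gamma|^2=\sqrt2\,\big(|u_0|^2+\sqrt2|u_1|^2-|u_2|^2\big)=\sqrt2\,L_0. \tag{4}$$
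Hence $\phi^2=\beta/\alpha$ and $(|\alpha|-|\beta|)^2=\sqrt2L_0$.

Put $\delta=d_0-d_2$, $\eta=d_1-d_3$ and $S=2+2|z|^2$. Since $S=d_0^2+d_2^2=d_1^2+d_3^2$,
$$L_0L_2=S-\delta^2-\eta^2-\sqrt2\,\delta\eta,\qquad L_1L_3=S-\delta^2-\eta^2+\sqrt2\,\delta\eta .$$
Therefore
$$\prod_jL_j=(S-\delta^2)^2+(S-\eta^2)^2-S^2=4|1-z^2|^2+4|1+z^2|^2-S^2=4(1-|z|^2)^2 .$$
So $L_0$ has no zero in $\Delta$. Since $|\alpha|>|\beta|$ at $0$, this inequality holds throughout $\Delta$. Thus $\phi$ is holomorphic, $|\phi|<1$, and
$$\prod_{j=0}^3\big(1-|\phi(i^jz)|^2\big)=\frac{4(1-|z|^2)}{\prod_j|\alpha(i^jz)|}.$$
Applying $\partial\bar\partial\log$ proves the first claim.

The Hermitian form (4) has rank three, so $\alpha,\beta,\gamma$ are independent linear forms in $u_0,u_1,u_2$. As $(\alpha:\gamma:\beta)=(1:\sqrt2\phi:\phi^2)$, we get $\mathbb C(\phi)=\mathbb C(u_1/u_0,u_2/u_0)$. The second claim follows. ∎

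## 3. Proof of Theorem B

### 3.1. Disk subgroups and rational functions

Write $W=W_m$. For $H\le W$, let $H^+$ be its subgroup of words of even length. Let $I_i\subset\mathbb{RP}^1$ be the closed arc from $b_{i-1}$ to $b_i$.

For $K\le W^+$ of finite index, glue closed half-planes to form
$$X_K=\big(K\backslash W\times\overline{\mathbb H}\big)\big/\!\sim,\qquad (Kw,z)\sim(Kwr_i,z)\quad(z\in I_i).$$
Send $(Kw,z)$ to $z$ if $w\in W^+$, and to $\bar z$ otherwise. This is the branched cover of $\mathbb P^1$ attached to $K\le W^+\cong\pi_1(\mathbb P^1\setminus b)$, where $r_ir_{i+1}$ is a loop around $b_i$. It has a distinguished lift $z\mapsto(K,z)$ of $\mathbb H$. Every connected finite cover unbranched outside $b$, with a chosen lift of $\mathbb H$, comes from a unique $K$.

The lifts of complex conjugation to $X_K$ are the left multiplications by reversing elements $g$ normalizing $K$. Such a lift is an involution exactly when $H=K\cup Kg$ is a group. It has fixed points exactly when it fixes an edge, that is, when $Kg$ contains a reflection. By Riemann–Hurwitz, (2) says that $X_K$ has genus zero.

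So for a disk subgroup $H$ we may identify $X_{H^+}$, with its involution, with $(\mathbb P^1,\,x\mapsto\bar x)$. The covering map becomes a real rational function. The distinguished lift avoids $\mathbb{RP}^1$, and we normalize it to take values in $\mathbb H$. This lift is $f_{H,b}$.

Conversely, every inverse branch $\mathbb H\to\mathbb H$ of a real rational function with critical values in $b$ equals $f_{H,b}$ for a unique disk subgroup $H$.

### 3.2. The isometry equation as an identity of divisors

Algebraicity is known [M2, CXY]. We include a short proof by the Zariski closure method used in [J, §6] and [X].

**Lemma 2.** Every isometry is algebraic.

*Proof.* Work on $\Delta$ with $F(0)=0$. Let $Z\subset\mathbb C^{p+1}$ be the Zariski closure of the graph $\Gamma(z)=(z,F(z))$; it is irreducible. On $\Delta^{p+1}\times\Delta^{p+1}$ put
$$\Phi(x,y)=\sum_j\lambda_j\log(1-x_j\bar y_j)-\log(1-x_0\bar y_0).$$
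Polarizing (1) gives $\Phi(\Gamma(z),\Gamma(w))=0$. Each Taylor coefficient of $\Phi(x,\Gamma(w))$ in $\bar w$ is a polynomial in $x$. Hence $\Phi(x,\Gamma(w))=0$ for all $x\in Z\cap\Delta^{p+1}$.

Take a smooth point $x$ of $Z$ on the graph, and $\xi\in T_xZ$. The derivative $\partial_\xi\Phi(x,y)$ is rational in $\bar y$ and vanishes for $y$ on the graph, hence for $y\in Z\cap\Delta^{p+1}$. Differentiating in $\bar y$ at $y=x$ gives
$$\sum_j\frac{\lambda_j|\xi_j|^2}{(1-|x_j|^2)^2}=\frac{|\xi_0|^2}{(1-|x_0|^2)^2}.$$
So $\xi\mapsto\xi_0$ is injective, and $\dim Z=1$. ∎

Let $Y$ be a compact Riemann surface, with conjugate surface $\bar Y$. For a nonconstant meromorphic function $u$ on $Y$, define on $Y\times\bar Y$
$$B_u=\frac{du(a)\,d\overline{u(a')}}{\big(u(a)-\overline{u(a')}\big)^2},\qquad D_u=\{(a,a'):u(a)=\overline{u(a')}\}.$$
We regard $D_u$ as a reduced divisor. On the diagonal, $B_u=-\frac14u^*\omega$.

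**Lemma 3.** For real numbers $c_j$, we have $\sum c_jB_{u_j}=0$ if and only if $\sum c_jD_{u_j}=0$.

*Proof.* The form $B_u$ is holomorphic off $D_u$. Near a general point of a component of $\bigcup D_{u_j}$, choose coordinates $s$ on $Y$ and $t$ on $\bar Y$ in which this component is $s=t$. If $D_u$ contains it, then for some local biholomorphism $\psi$,
$$B_u=\frac{\psi'(s)\psi'(t)\,ds\,dt}{(\psi(s)-\psi(t))^2}=\frac{ds\,dt}{(s-t)^2}+\text{holomorphic}.$$
So $\sum c_jB_{u_j}$ is holomorphic exactly when $\sum c_jD_{u_j}=0$. In that case, fix a general $a'$. We obtain a holomorphic one-form on $Y$ which is the differential of a meromorphic function, so it vanishes. ∎

**Lemma 4.** Each component of an isometry is an inverse branch of a real rational function whose critical values all lie in $\mathbb{RP}^1$.

*Proof.* By Lemma 2, $z$ and the $f_j$ extend to meromorphic functions $z,x_j$ on a compact Riemann surface $Y$. Polarizing (1) gives
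$$\sum_j\lambda_jB_{x_j}=B_z. \tag{5}$$
By Lemma 3 and positivity of the weights, $D_{x_j}\subset D_z$. That is,
$$x_j(a)=\overline{x_j(a')}\ \Longrightarrow\ z(a)=\overline{z(a')}.$$
So $z$ is constant on the fibres of $x_j$. Thus $z=R_j(x_j)$ for a rational function $R_j$, and the same implication shows that $R_j$ is real.

Restricting (5) to the diagonal gives $R_j^*\omega\ge\lambda_j\omega$ on all of $R_j^{-1}(\mathbb C\setminus\mathbb R)$. Hence $R_j$ has no critical point there. ∎

### 3.3. Completion of the proof

By Lemma 4 and §3.1, every isometry has the form $(f_{H_j,b})_j$.

Now take any disk subgroups $H_j$ and any $b$. Choose a finite-index normal subgroup $K$ of $W$ contained in all the $H_j^+$. The finite group $G=W/K$ acts faithfully on $X=X_K$. We also write $H_j$ for its image in $G$. Let $x_j:X\to X/H_j^+=\mathbb P^1$ and $z:X\to X/G^+=\mathbb P^1$ be the quotient maps.

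The divisor $D_{x_j}$ is the sum of the graphs of the reversing elements of $H_j$. Likewise, $D_z$ is the sum of the graphs of all reversing elements of $G$. By Lemma 3, equation (5), and hence (1), is equivalent to (3).

For the index bound, fix a reversing $g\in H_j$, and put
$$J=\{i:g\notin H_i\},\qquad Q=\bigcap_{i\notin J}H_i\le H_j.$$
By (3), a reversing element lies in $Q$ exactly when it lies in no $H_i$ with $i\in J$. Let $c_1,\dots,c_n$ represent $Q^+\backslash G^+$, and let $a\in X$ be general. Consider the matrix
$$M_{\mu\nu}=\prod_{i\in J}\Big(x_i(c_\mu a)-\overline{x_i(gc_\nu a)}\Big).$$
An entry is nonzero exactly when $gc_\nu c_\mu^{-1}\in Q$, that is, when $\mu=\nu$. Expanding the product writes $M$ as a sum of $2^{|J|}$ matrices of rank at most one. Therefore
$$[G:H_j]\le n\le2^{p-1}.$$
Finally, each $R_j$ has at most $2\deg R_j-2$ critical values, so we can take $m\le p2^p$. ∎

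## 4. Proof of Theorem A

### Part (1)

Suppose $p-k\le2$. This direction is due to Ng and Chan; we give a short argument. Let $s_j=[G:H_j]$. Summing (3) over the reversing elements of $G$ gives $\sum1/s_j=k$.

Remove the components with $s_j=1$, which are automorphisms. If anything remains, it lies in $HI_{k'}(p')$ with $p'-k'\le2$ and $k'\le p'/2$. For $p'\le3$, apply [Ng]. Otherwise $p'=4$, $k'=2$, and each $H_j$ is the kernel of a quadratic character $\chi_j$.

Let $\epsilon$ be the character with kernel $G^+$. Condition (3) says that $\sum\chi_j=\sum\epsilon\chi_j$. By independence of characters, the $\chi_j$ form two pairs $\{\chi,\epsilon\chi\}$. Each pair gives an element of $HI_1(2)$, which is a square root embedding by [Ng]. So the map is of Mok type.

Now suppose $q=p-k-2\ge1$. In an isometry of Mok type with at least two components, *every component is a rational function of another component*. Indeed, the first substitution with at least two components creates this property, and every later substitution preserves it.

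Write $\phi_j(z)=\phi(i^jz)$. Substitute a $q$-th root embedding into $\phi_3$, choosing its branch points different from $\phi_3(-1)$. Then adjoin $k-1$ copies of $z$. The result lies in $HI_k(p)$.

By Proposition 1, each component other than $\phi_0$ extends meromorphically across at least one of $1,-i,-1$, while $\phi_0$ extends across none of them. So $\phi_0$ is not a rational function of another component, and the map is not of Mok type.

### Part (2)

For $0\le a<n$ put $f_{a,n}=e^{\pi ia/n}z^{1/n}$. With $\theta=\arg z$,
$$f_{a,n}^*\omega=\frac{|dz/z|^2}{n^2\sin^2\big((\theta+\pi a)/n\big)}=\Big|\frac{dz}z\Big|^2\sum_{\nu\in a+n\mathbb Z}\frac1{(\theta+\pi \nu)^2}.$$
Hence $(f_{a_j,n_j})_j$ is an isometry with weights $1$ exactly when the classes $a_j+n_j\mathbb Z$ partition $\mathbb Z$.

For a prime $\ell\ge5$, take the disjoint classes
$$0\bmod6,\qquad 1\bmod2\ell,\qquad 2\bmod3\ell,$$
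and complete them to a partition using classes modulo $6\ell$. For $\ell=5$ this is Porubský's example [P]. Let $F_\ell$ be the resulting isometry.

Suppose that $F_\ell$ is obtained by substitutions. By (3), weights never exceed $1$, so all the weights used equal $1$. Let $F'$ be the result of the first substitution with at least two components.

Each component of $F'$ is a real rational function of some component $f_{a,n}$ of $F_\ell$, and it generates a field between $\mathbb C(z)$ and $\mathbb C(f_{a,n})$. Up to an automorphism it is therefore $f_{a',n'}$, with $a+n\mathbb Z\subset a'+n'\mathbb Z$. So $F'$ corresponds to a coarser partition into proper residue classes.

No proper residue class contains two of the three displayed classes. Also, disjoint classes cannot have coprime moduli. It follows that all three classes occur unchanged in $F'$.

Thus $F'$ has components of degrees $6$ and $3\ell$, so it is not a root embedding. By Theorem B it has more than $\log_2(3\ell)$ components. Letting $\ell\to\infty$ proves (2).

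### Part (3)

Let $\Gamma$ be the Euclidean group generated by the reflections in the lines $v=0$, $u=v$ and $u+v=1$. It is a quotient of $W_3$. With integers $a\equiv b\pmod2$, its reversing elements fall into the following sets:
$$\begin{aligned}
\mathsf A_i&:\ (u,v)\mapsto(a-u,\ b+v), && b\equiv i \pmod 4,\\
\mathsf B_i&:\ (u,v)\mapsto(a+u,\ b-v), && b\equiv i \pmod 4,\\
\mathsf C_i&:\ (u,v)\mapsto(a,b)\pm(v,u), && b\equiv i \pmod 2.
\end{aligned}$$
Write unions by juxtaposition. Composing the formulas shows that each of
$$\mathsf A_0\mathsf B_1,\quad \mathsf A_0\mathsf B_3,\quad \mathsf A_2\mathsf B_0,\quad \mathsf A_2\mathsf B_2,\quad \mathsf A_1\mathsf A_3\mathsf B_0\mathsf B_2,\quad \mathsf A_1\mathsf A_3\mathsf B_1\mathsf B_3\mathsf C_1,\quad \mathsf C_0,\quad \mathsf C_0\mathsf C_1$$
is the set of reversing elements of a subgroup. Call these subgroups $H_1,\dots,H_8$. Their indices are $8,8,8,8,4,2,4,2$.

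Each $H_j$ contains a reflection and a half-turn. So $H_j^+\backslash\mathbb R^2$ is a sphere, and the preimage of $H_j$ in $W_3$ is a disk subgroup. Every reversing element is covered exactly twice. Theorem B therefore gives an element of $HI_2(8)$.

Suppose its first component occurs in an isometry of Mok type. After a real change of coordinate, $R_1$ is then a real rational function of $x^q$ with $q>1$. As $q$ divides $8$, the function $R_1$ is even. The map $x\mapsto-\bar x$ lifts conjugation, has fixed points, and commutes with $x\mapsto\bar x$. By §3.1, some reflection of $\Gamma$ outside $H_1$ normalizes $H_1$.

The reflections in $H_1$ are exactly the reflections of $\Gamma$ with vertical mirrors. A diagonal reflection does not preserve this direction. A horizontal reflection $(u,v)\mapsto(u,b-v)$ has $b$ even, and it conjugates $\mathsf B_1$ to $\mathsf B_3$. This contradiction proves (3). ∎

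## 5. Exact covers of finite groups

A *graded group* is a finite group $G$ with a subgroup $G^+$ of index two. Elements outside $G^+$ are *reversing*. An *exact cover* is a family of subgroups $H_j\not\le G^+$ with positive weights satisfying (3). We write $O^2(L)$ for the subgroup generated by the elements of odd order in $L$.

Exact covers restrict to any subgroup containing a reversing element. They also pass to $G/N$ when $N\le G^+$ is normal in $G$: averaging (3) over $Ng$ gives $H_jN/N$ the weight $\lambda_j|H_j\cap N|/|N|$.

Call a subgroup *admissible* if it belongs to some exact cover. An average of exact covers is an exact cover, so all admissible subgroups belong to a single one. For reversing $g$, let $P(g)$ be the intersection of the admissible subgroups containing $g$. Then $P(g^x)=P(g)^x$.

**Lemma 5.** Let $g$ be reversing.

(a) If $h\in P(g)$ is reversing, then $P(h)=P(g)$. If also $h^x\in P(g)$, then $x$ normalizes $P(g)$.

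(b) $O^2(C_G(g))\le P(g)$.

(c) If $L=O^2(L)$, and $g$ normalizes $L$ and induces an inner automorphism of it, then $L\le P(g)$.

*Proof.* (a) Every admissible subgroup containing $g$ contains $h$. Both collections have total weight $1$, so they coincide. The second assertion follows from $P(h^x)=P(h)^x$.

(b) Let $y$ have odd order and commute with $g$. The elements $g$ and $gy$ have the same $2$-part, which is reversing and is a power of each. By (a), $P(gy)=P(g)$, so $y\in P(g)$.

(c) Choose $l\in L$ such that $c=gl^{-1}$ centralizes $L$. By (b), $L\le P(c)$. Hence $g\in P(c)$ and $P(g)=P(c)$. ∎

Call the following graded groups *exceptional*, where the index-two subgroup is the simple socle:

- $PGL_2(q)$, with $q\ge5$ odd;
- $PSL_3(4)$ extended by a graph-field involution.

**Proposition 6.** Let $T$ be a nonabelian finite simple group, and let $\tau\in\operatorname{Aut}T\setminus T$ be an involution. Put $A=T\langle\tau\rangle$ and $A^+=T$. If $A$ is not exceptional, then it has no proper admissible subgroup.

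*Proof.* We use induction on $|T|$. By Lemma 5(a), it suffices to show that $P(g)=A$ for one reversing $g$. In particular, we may replace $\tau$ by any involution in $T\tau$. We first give two tests.

**Test 1.** It suffices to find a reversing $g$ and $g$-invariant subgroups generating $T$, such that each of these subgroups $L$ satisfies one of the following:

- the hypothesis of Lemma 5(c);
- $L$ is a proper quasisimple subgroup, $g$ is an involution, and $L\langle g\rangle/Z(L)$ is not exceptional.

In the second case, $L\langle g\rangle/Z(L)$ has no proper admissible subgroup, by induction or by Lemma 5(c). So every admissible $H\le L\langle g\rangle$ satisfies $(H\cap L)Z(L)=L$. As $L$ is perfect, $L\le H$. Thus $L\le P(g)$ in both cases.

**Test 2.** Suppose $C=C_T(\tau)$ is maximal in $T$. Then each of the following conditions suffices:

(i) $C=O^2(C)$.

(ii) The last term $E$ of the derived series of $C$ is quasisimple, and $E\langle\tau'\rangle/Z(E)$ is not exceptional for any reversing involution $\tau'\in C_A(\tau)$.

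(iii) All involutions in $T\tau$ are conjugate in $\operatorname{Aut}T$, the centre of $C$ is trivial, and $O^2(C)$ has even order.

To prove this, suppose $P=P(\tau)\ne A$. Then $P$ is not normal in $A$, so Lemma 5(a) and maximality give $N_T(P)=C$. Hence $P\le C_A(\tau)$, and $\tau$ is the only one of its conjugates that lies in $P$. Since $A$ is almost simple, Glauberman's $Z^*$-theorem [G] provides a conjugate $\tau'=\tau^x\ne\tau$, with $x\in T$, that commutes with $\tau$.

In case (i), Lemma 5(b) gives $\tau'\in P$, a contradiction.

In case (ii), the argument of Test 1 gives $E\le P(\tau')\le C_A(\tau)^x$. Thus $E=E^x$, so $x\in N_T(E)=C$, a contradiction.

In case (iii), take an involution $u\in O^2(C)$. Then $\tau u\in P$, so $C_T(\tau u)\le N_T(P)=C$. These two groups have the same order, so $u\in Z(C)$, a contradiction.

We now go through the simple groups. Automorphisms and centralizers are described in [GLS, §§2.5, 4.5, 4.9] and [At]. For the maximality statements, see [At, BGL, BHR, KL, LS].

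*Alternating groups.* The group $\mathrm{Sym}_5\cong PGL_2(5)$ is exceptional. The additional extensions of $\mathrm{Alt}_6$ are $PGL_2(9)$, which is exceptional, and $M_{10}$, which has no outer involution. So let $A=\mathrm{Sym}_n$ with $n\ge6$.

By Lemma 5(b), $P((12))$ contains $\mathrm{Alt}\{3,\dots,n\}$. It therefore contains $(12)(34)(56)$, and hence also the commuting element $(135)(246)$. These elements generate $A$.

*Sporadic groups.* Twelve have outer automorphisms. Test 2 handles ten of them:

| $T$ | $C$ | condition |
|---|---|---|
| $M_{22},\ J_3,\ McL,\ O'N,\ Fi_{24}'$ | $2^3{:}L_3(2),\ L_2(17),\ M_{11},\ J_1,\ Fi_{23}$ | (i) |
| $HS,\ Suz,\ He,\ Fi_{22}$ | $\mathrm{Sym}_8,\ J_2{:}2,\ 3.\mathrm{Sym}_7,\ O_8^+(2){:}\mathrm{Sym}_3$ | (ii) |
| $J_2$ | $PGL_2(7)$ | (iii) |

For $M_{12}$ and $HN$ there is one class of outer involutions. The centralizers $C_A(\tau)$ are $2^2\times\mathrm{Alt}_5$ and $2\times\mathrm{Sym}_{10}$. By Lemma 5(b), $P(\tau)$ contains at least $16$, respectively $631$, conjugates of $\tau$. By Lemma 5(a), its normalizer is transitive on the conjugates that it contains. So this normalizer has order greater than $1320$, respectively $12!$. These are the largest orders of maximal subgroups of $A$ other than $T$. Hence $P(\tau)$ is normal, and equals $A$.

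*Groups of Lie type.* We omit groups isomorphic to alternating groups. We regard $PSL_3(2)$, $PSU_4(2)$ and $G_2(2)'$ as $PSL_2(7)$, $PSp_4(3)$ and $PSU_3(3)$. The Tits group has no outer involution. Write $SL^+=SL$ and $SL^-=SU$. The involution $\tau$ is of field, graph-field, graph or diagonal type, and diagonal type requires $q$ odd.

1. *Field and graph-field type.* Here $C$ is a maximal subfield or twisted subgroup with trivial centre, and all involutions of $T\tau$ are conjugate in $\operatorname{Aut}T$. The group $O^2(C)$ has even order unless $C$ has type $A_1(2)$, ${}^2B_2(2)$ or ${}^2A_2(2)$. These cases give $\mathrm{Alt}_5$, $\mathrm{Alt}_6$ and the exceptional extension of $PSL_3(4)$. Otherwise apply Test 2(iii).

2. *Graph type for $E_6^\pm(q)$, or for $\Omega_{2n}^\pm(q)$ with $q$ even and $n\ge4$.* Choose $\tau$ with $C=F_4(q)$, respectively $C=Sp_{2n-2}(q)$. These subgroups are maximal and perfect. Apply Test 2(i).

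3. *Graph type for $PSL_n^\pm(q)$, $n\ge3$.* Use an orthonormal basis in the unitary case. The coset contains an involution $g:x\mapsto D^{-1}(x^{\mathsf T})^{-1}D$ with $D$ diagonal. For $n=3$ we have $q\ge3$, and after conjugating in $\operatorname{Aut}T$ we may take $D=1$. Then $g$ is inner on the coordinate subgroups $SL_2^\pm(q)$, which generate $T$. For $n\ge4$, the coordinate subgroups $SL_{n-1}^\pm(q)$ are quasisimple and generate $T$, and $g$ induces graph automorphisms on them. Apply Test 1.

4. *Diagonal type for $PSL_n^\pm(q)$ with $n\ge4$, $PSp_{2n}(q)$ with $n\ge3$, or $E_7(q)$.* Choose a $2$-element $g\in T\tau$ in the diagonal torus of $PGL_n^\pm(q)$, or in the split torus of the adjoint group in the last two cases. It normalizes the coordinate subgroups $SL_3^\pm(q)$, respectively the subgroups generated by the Levi root subsystems of type $A_2$. These generate $T$; in the symplectic case, the short root subgroups generate because $q$ is odd. In type $A_2$ the outer diagonal automorphism group has odd order, so $g$ is inner on each of these subgroups. Apply Test 1.

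5. *Diagonal type for $PSp_4(q)$.* Choose $\tau$ whose centralizer is the maximal subgroup $PSL_2(q^2).2$, an extension by a field automorphism. Apply Test 2(ii).

6. *Diagonal or graph type for orthogonal groups of dimension at least $7$, $q$ odd.* After conjugating by triality if necessary, $\tau$ is induced by a similarity $t$ with scalar square. So $t$ is self-adjoint or skew-adjoint, and the space is an orthogonal sum of nondegenerate $t$-invariant subspaces $V_i$ of dimension at most $2$. The subgroups $\Omega(V_i^\perp)$ generate $T$. They are quasisimple orthogonal groups of dimension at least $5$, so they give no exceptional extension. Apply Test 1.

The only remaining case is $PGL_2(q)$, which is exceptional. ∎

**Lemma 7.** Let $T$ be a simple factor of a nonabelian minimal normal subgroup of a graded group $G$, and let $\tau$ be a reversing involution. Then either $T\le P(\tau)$, or $\tau$ normalizes $T$ and $T\langle\tau\rangle$ is exceptional. In both cases $P(\tau)\cap T\ne1$.

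*Proof.* Suppose $T^\tau\ne T$. By Lemma 5(b), $P(\tau)$ contains $D=\{xx^\tau:x\in T\}$. Take an involution $u\in T$. The involution $\tau'=\tau uu^\tau$ lies in $P(\tau)$, so $P(\tau)$ also contains every $xx^{\tau'}=x(x^u)^\tau$. Thus $P(\tau)\cap T^\tau\neq1$. This intersection is normalized by $D$, so it equals $T^\tau$. Hence $T\le P(\tau)$.

If $T^\tau=T$, apply Lemma 5(c) or Proposition 6. In the exceptional cases, $O^2(C_T(\tau))$ is cyclic of odd order $(q\pm1)/2>1$, or has order $9$. It lies in $P(\tau)$ by Lemma 5(b). ∎

**Proposition 8.** Suppose every member of an exact cover of $G$ contains a reversing involution. Then every member contains every nonabelian minimal normal subgroup of $G$.

*Proof.* Suppose a member $H$ does not contain some simple factor $T$, and let $\tau\in H$ be a reversing involution. By Lemma 7, $A=T\langle\tau\rangle$ is exceptional. Note that $\operatorname{Aut}T$ contains only one exceptional extension of $T$.

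Choose $s\in T\tau$ as follows. If $A=PGL_2(q)$, let $s$ have order $q\pm1$, with the sign chosen so that this order is divisible by $4$. If $T=PSL_3(4)$, let $s$ have order $8$; such elements exist [At].

A member containing $T$ contains $s$ if and only if it contains $\tau$. The members containing both $T$ and $\tau$ have total weight less than $1$. So some member $H'$ contains $s$ but not $T$.

Let $\tau'\in H'$ be a reversing involution. By Lemma 7, it induces on $T$ an outer involution belonging to $A$. The proper subgroup $M=H'\cap T$ contains $E=O^2(C_T(\tau'))\ne1$, and is normalized by $s$ and $\tau'$. We now work in $A$.

If $A=PGL_2(q)$, then $E\langle\tau'\rangle$ and $\langle s\rangle$ are cyclic, of orders $q-1$ and $q+1$ in some order. By Dickson's list of subgroups, they generate $A$. So $M$ is normal in $T$, a contradiction.

If $T=PSL_3(4)$, then $E$ is a Sylow $3$-subgroup and
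$$C_T(\tau')=N_T(E)=3^2{:}Q_8.$$
By the list of maximal subgroups [At], either $E$ is normal in $M$ or $M\cong\mathrm{Alt}_6$. In the first case, $s$ lies in $N_A(E)=(3^2{:}Q_8)\times2$, which has no element of order $8$. In the second case, a Sylow $3$-subgroup is self-centralizing in $\operatorname{Aut}(\mathrm{Alt}_6)$, so $\tau'$ centralizes $M$. This contradicts $|C_T(\tau')|=72$. ∎

## 6. Proof of Theorem C

Use $X$ and $G$ from §3.3, and let $H$ be the subgroup belonging to $f$. For $H\le K\le G$, the curve $X/K^+$ has genus zero and has real points, since it is the image of $X/H^+$. So every chain of subgroups from $H$ to $G$ factors $R$ into real rational maps.

Take a chief series $1=N_0<\dots<N_r=G^+<G$, and consider the chain $HN_i$. To study one step, pass to $G/N_{i-1}$ acting on $X/N_{i-1}$. Every member of the induced exact cover still contains a reversing involution. We may therefore assume that the step is $H\le HN$, with $N\le G^+$ minimal normal in $G$.

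If $N$ is nonabelian, then $HN=H$ by Proposition 8. So let $N$ be an elementary abelian $\ell$-group. Identify the coset space $HN/H$ with the $H$-module $V=N/(N\cap H)$.

A composition series of $V$ refines the step into steps $K<K'$, one for each composition factor $U$. Let $L$ and $L^+$ be the images of $H$ and $H^+$ in $GL(U)$. The corresponding map
$$\rho:X/K^+\to X/K'^+$$
has degree $v=|U|$ and monodromy group $U\rtimes L^+$.

The *index* of a permutation of $U$ is $v$ minus its number of cycles. By Riemann–Hurwitz, the indices of the local monodromies of $\rho$ sum to $2v-2$. We use two values:

- A nontrivial translation has index $v(1-1/\ell)$.
- An affine map whose linear part generates a group of order $n>1$ acting freely on $U\setminus0$ has index $(v-1)(1-1/n)$.

Call a branch point *linear* if its local monodromy has nontrivial linear part. These are the branch points of the associated Galois cover of $\mathbb P^1$ with group $L^+$. Fix a reversing involution $\tau\in H$.

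### Case 1: $\ell$ is odd

Let $g\in H$ be reversing, with $2$-part $t$. By Lemma 5(b), $C_N(t)\le H$. By coprime action, $t$ has no nonzero fixed vector in $V$ or in $U$. Hence $g$ has none in $U$.

In particular, $\tau$ acts as $-1$. If some $x\in H^+$ acted as an involution, then $\tau x$ would fix a nonzero vector. So $L^+$ has odd order, $L=L^+\times\{\pm1\}$, and $L^+$ is irreducible. Every reversing involution of $K'$ therefore has linear part $-1$.

A point of $X$ above a real point of $X/K'^+$ has dihedral stabilizer in $K'$. The rotations in this stabilizer are products of two reversing involutions, so they have trivial linear part. Hence the linear branch points are nonreal, and occur in conjugate pairs.

We claim that a nontrivial element of $L^+$ fixes at most $v/5$ vectors. This is clear for $\ell\ge5$. For $\ell=3$, it suffices to exclude transvections. Two transvections over $\mathbb F_3$ either generate a $3$-group, or induce $SL_2(3)$ on the span of their centres. The latter is impossible since $|L^+|$ is odd. By the Baer–Suzuki theorem, a transvection would then lie in $O_3(L^+)$. This subgroup is trivial by irreducibility, which proves the claim.

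All nontrivial cycles have length at least $3$. So each linear branch point has index at least $\frac23\cdot\frac45v>v/2$. There are therefore zero or two such points.

If there are two, then $L^+$ is cyclic of order $n\ge3$, and both local monodromies generate it. Being irreducible, it acts freely on $U\setminus0$. The translations must then contribute total index $2(v-1)/n$. This number is positive and less than $2v/3$, whereas each nontrivial translation contributes at least $2v/3$. This is impossible.

Hence $L^+=1$ and $v=\ell$, so $\rho$ is a cyclic cover with two ramification points. Complex conjugation inverts the deck group. A generator rotates through opposite angles at its two fixed points, and $\ell>2$, so conjugation fixes each of these points. Thus $\rho=z^\ell$ in suitable real coordinates.

### Case 2: $\ell=2$

Let $g\in H$ be reversing. Write $g=ty$, where $t$ is its $2$-part and $y$ is its part of odd order. The point stabilizers of $HN$ on $V$ are conjugates of $H$, hence admissible. By Lemma 5(b), $y$ fixes every point fixed by $t$.

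Now $V=C_V(y)\oplus[V,y]$. If $[V,y]\ne0$, then the $2$-element $t$ fixes a nonzero vector in it, which is impossible. So every reversing element of $H$ acts on $V$ with $2$-power order.

If some reversing element acts trivially on $U$, then $L$ is a $2$-group. Irreducibility gives $v=2$, and we are done.

Otherwise $L$ is a graded group whose reversing elements are all $2$-elements. In such a group, the subgroups $\langle g\rangle$ with $g$ reversing form an exact cover, so $P(\tau)=\langle\tau\rangle$. The same holds in every graded quotient of $L$. By Lemma 7, $L$ has no nonabelian chief factor, so it is solvable.

Since $O_2(L)=1$, the Fitting subgroup $F$ of $L$ is nontrivial and has odd order. No reversing element centralizes a nontrivial element of $F$. Hence $\tau$ inverts $F$, the group $F$ is abelian, and $C_L(F)=F$.

For $x\in L^+$, the element $\tau x$ has $2$-power order, so $x$ acts on $F$ with $2$-power order. If this action were nontrivial, some power $x'$ would act as an involution. Then $\tau x'$ would centralize a nontrivial element of $F$. Hence $L^+=F$.

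Every subgroup of $F$ is now normal in $L$. By irreducibility, $F$ acts freely on $U\setminus0$. So $F$ is cyclic, of odd order $n\ge3$.

Each linear branch point has index at least $\frac23(v-1)$, so there are two or three of them.

- If there are three, all their linear parts have order $3$. Then $n=3$, $L\cong\mathrm{Sym}_3$ and $v=4$.
- If there are two, the translations contribute $2(v-1)/n$, which must be a multiple of $v/2$. So $v$ divides $4$, and again $v=4$ and $n=3$.

In both cases $\rho$ has degree $4$ and monodromy group $\mathrm{Alt}_4$.

### Conclusion

This proves the stated factorization of $R$. Each factor is invertible by radicals, so $f$ is expressible by radicals.

If $\deg R$ is odd, only real Möbius maps and the maps $z^\ell$ occur. Since $z^\ell$ commutes with $z\mapsto-z$, we may choose the intermediate coordinates so that all the successive inverse branches map $\mathbb H$ to $\mathbb H$. Up to automorphisms, each is then $e^{\pi ia/\ell}z^{1/\ell}$ with $0\le a<\ell$. Thus $f$ is a composition of automorphisms and components of root embeddings, and so it is a component of an isometry of Mok type. ∎
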